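\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\allowdisplaybreaks

\newcommand{\abs}[1]{|#1|}
\newcommand{\Babs}[1]{\Big|#1\Big|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\BNorm}[2]{\Big\|#1\Big\|_{#2}}
\newcommand{\pair}[2]{\langle #1,#2 \rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\operatorname{BMO}}

\swapnumbers \numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Paraproducts in uniformly convex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

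\begin{abstract}
We characterise the Banach spaces in which dyadic paraproducts with scalar BMO symbols are bounded, answering a question of Hyt\"onen. The condition is the existence of a certain bounded convex function. The resulting class lies halfway between the UMD spaces and the uniformly convex ones: paraproducts are bounded if singular integrals with $n$ scales have norm $O(n^\theta)$ for some $\theta<\frac12$, and only if they have norm $O(n^{1/2})$.

In particular, martingale type $p$ and martingale cotype $q$ guarantee boundedness if and only if $1/p-1/q<1/2$. We also identify the best growth exponent of finite singular integrals in every Banach space.
\end{abstract}

\maketitle

\section{Introduction}

Singular integrals are assembled from two kinds of model operators: cancellative shifts, and the paraproducts
\begin{equation*}
  \Pi_bf=\sum_{k\geq 1}\D_kb\,\E_{k-1}f,\qquad b\in\BMO.
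\end{equation*}
Here $\E_k$ averages over the dyadic intervals of generation $k$, and $\D_k=\E_k-\E_{k-1}$. When $f$ takes values in a Banach space $\X$, the cancellative operators are bounded exactly when $\X$ is a UMD space \cite{Bourgain,Burk83}. Paraproducts are bounded in these spaces too, by a result of Bourgain recorded in \cite{FW}.

For paraproducts, however, there is no converse. Hyt\"onen \cite{H} discovered that they are also bounded in all spaces of martingale type $2$, a condition that neither implies nor follows from UMD, and asked for the maximal class of admissible spaces. The purpose of this paper is to find this class and to locate it among the classical ones.

\begin{definition}
Let $P_n(\X)$ be the supremum of the norms on $L_2([0,1);\X)$ of the paraproducts restricted to $1\leq k\leq n$, taken over all scalar symbols of dyadic BMO norm at most one. We say that $\X$ has the \emph{paraproduct property} if $\sup_nP_n(\X)<\infty$.
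\end{definition}

Any other exponent $s\in(1,\infty)$ in place of $2$ gives a comparable quantity (Lemma \ref{lem:qv}). Our first result is a geometric characterisation. The terminology is explained in Section \ref{sec:setup}.

\begin{theorem}\label{thm:char}
The following conditions on a Banach space $\X$ are equivalent.
\begin{enumerate}
  \item\label{c:P} $\X$ has the paraproduct property.
  \item\label{c:all} For every $s\in(1,\infty)$ and every regular filtration, in particular for the dyadic cubes of any doubling metric measure space,
  \begin{equation*}
    \Norm{\Pi_bf}{L_s(\X)}\lesssim\Norm{b}{\BMO}\Norm{f}{L_s(\X)}.
  \end{equation*}
  \item\label{c:qv} All martingales $(f_k)$ in the unit ball of $\X$ and $(g_k)$ in the unit ball of $\X'$, adapted to a common filtration, satisfy
  \begin{equation*}
    \E\sum_k\pair{f_{k-1}}{g_k-g_{k-1}}^2\lesssim 1.
  \end{equation*}
  \item\label{c:U} On the product $B$ of the open unit balls of $\X$ and $\X'$, there is a bounded convex function $U$ such that
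  \begin{equation}\label{eq:U}
    \frac{U(x+u,y+v)+U(x-u,y-v)}{2}\geq U(x,y)+\pair{x}{v}^2
  \end{equation}
  whenever $(x\pm u,y\pm v)\in B$.
\end{enumerate}
\end{theorem}

This is a counterpart of Burkholder's characterisation of UMD spaces \cite{Burk81}, whose extremal function method we use. The version of that theorem in \cite{KKV} is particularly close in form.

To see how large the class is, we return to the main result of \cite{H}. A singular integral whose kernel lives on $n$ dyadic scales has norm $O(n)$ in every Banach space. It was shown there, extending a theorem of Hyt\"onen and Naor on finite Hilbert transforms, that this improves to $O(n^\theta)$ for some $\theta<1$ if $\X$ has an equivalent uniformly convex norm. The UMD spaces are those where $\theta=0$ is possible. It turns out that the paraproducts single out the midpoint of this scale.

We measure the growth by the largest norm $\tau_n(\X)$ on $L_2(\X)$ of a martingale shift with $n$ steps (Definition \ref{def:shift}).

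\begin{theorem}\label{thm:main}
Let $\X$ be any Banach space.
\begin{enumerate}
  \item\label{m:suff} We have
  \begin{equation*}
    P_n(\X)\lesssim\sum_{1\leq 4^j\leq n}2^{-j}\tau_{4^j}(\X).
  \end{equation*}
  In particular, $\X$ has the paraproduct property if $\sum_{j\geq0}2^{-j}\tau_{4^j}(\X)<\infty$.
  \item\label{m:nec} If $\X$ has the paraproduct property, then $\tau_n(\X)\lesssim n^{1/2}$, and $\X$ has an equivalent uniformly convex norm.
  \item\label{m:cz} Every singular integral with $n$ scales has norm $\lesssim\tau_n(\X)$ on $L_2(\mu;\X)$. Conversely, if $\theta\in[0,1)$ and all these operators have norm $\lesssim n^\theta$, then $\tau_n(\X)\lesssim(n\log 2n)^\theta$.
\end{enumerate}
Thus $\X$ has the paraproduct property if singular integrals with $n$ scales have norm $O(n^\theta)$ for some $\theta<\frac12$, and only if they have norm $O(n^{1/2})$.
\end{theorem}

In a space of martingale type $p$, the estimate obtained in \cite{H} is $P_n(\X)\lesssim n^{1/p-1/2}$. The sharp bound involves the cotype as well.

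\begin{theorem}\label{thm:type}
Let $1<p\leq2\leq q<\infty$ and $\theta:=1/p-1/q$.
\begin{enumerate}
  \item\label{t:up} If $\X$ has martingale type $p$ and martingale cotype $q$, then
  \begin{equation*}
    P_n(\X)\lesssim\begin{cases}1,&\theta<\frac12,\\ \log 2n,&\theta=\frac12,\\ n^{\theta-1/2},&\theta>\frac12.\end{cases}
  \end{equation*}
  \item\label{t:low} If $\theta\geq\frac12$, then some space of martingale type $p$ and martingale cotype $q$ fails the paraproduct property. For large $n$, it satisfies $P_n(\X)\gtrsim n^{\theta-1/2}$ if $\theta>\frac12$, and $P_n(\X)\gtrsim(\log n)^c$ with some $c>0$ if $\theta=\frac12$.
\end{enumerate}
\end{theorem}

Nontrivial martingale type and finite martingale cotype imply each other \cite{Pisier75}. Hence part \eqref{t:up} contains the case of martingale type $2$, and it shows that martingale \emph{cotype} $2$ is sufficient too. It also covers spaces that have neither these properties nor UMD, such as Qiu's iterated $L_p(L_q)$ spaces \cite{Qiu} with $p<2<q$ and $\theta<\frac12$.

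The main step is Theorem \ref{thm:main}\eqref{m:suff}. We write a paraproduct as a sum of shifts, the $j$-th of which has size $2^{-j}$ and about $4^j$ steps, no matter how many generations the paraproduct has. Sampling a martingale at its oscillation times goes back to L\'epingle \cite{Lep}, and has been applied to scalar paraproducts in \cite{KZK}. Telescoping over a sequence of partitions is the method of L\^e's stochastic sewing lemma in Banach spaces \cite{Le}, where a similar balance of exponents appears.

\section{Set-up}\label{sec:setup}

Scalars are real, and a complex Banach space is regarded as a real one. We assume that $\X\neq\{0\}$. We use martingale type and cotype as in \cite{H} and \cite[Section 3.5.d]{HNVW}, including the freedom to choose the exponent of integrability in their definitions.

A \emph{filtration of length $n$} is a sequence $\mathscr F_0\subseteq\cdots\subseteq\mathscr F_n$ of $\sigma$-algebras on a finite probability space without null points. Finite spaces suffice, as all estimates will be uniform. We write
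\begin{equation*}
  f_k=\E_kf=\E(f|\mathscr F_k),\qquad\D_k=\E_k-\E_{k-1},\qquad
  \Norm{b}{\BMO}^2=\max_k\Norm{\E_k\abs{b-b_k}^2}{\infty}.
\end{equation*}
The pairing of two functions includes integration in the expressions $\pair{Sf}{g}$, $\pair{Tf}{g}$ and $\pair{\Pi_bf}{g}$; under an expectation sign, pairings are pointwise.

The \emph{children} of an atom of $\mathscr F_{k-1}$ are the atoms of $\mathscr F_k$ that it contains. The filtration is \emph{regular} with constant $\rho$ if each child has at least $1/\rho$ times the measure of its parent. Then $\E_k\phi\leq\rho\,\E_{k-1}\phi$ for $\phi\geq0$. The filtration is \emph{dyadic} if $\mathscr F_0$ is trivial and every atom has two children of equal measure. Finitely many generations of dyadic cubes in a doubling metric measure space form a regular filtration on each top cube. Implied constants may depend on $s$ and $\rho$, and on whatever is assumed about $\X$, but never on $n$.

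\begin{definition}\label{def:shift}
A \emph{shift with $n$ steps} is an operator
\begin{equation*}
  S=\sum_{k=1}^n\D_kA_k\D_k,
\end{equation*}
where each $A_k$ is a contraction on the scalar spaces $L_1$ and $L_\infty$ that commutes with multiplication by $\mathscr F_{k-1}$-measurable functions. We denote by $\tau_n=\tau_n(\X)$ the supremum of the norms on $L_2(\X)$ of all shifts with $n$ steps, over all filtrations.
\end{definition}

Each $A_k$ is contractive on $L_2(\X)$. It is immediate that $\tau_n$ is non-decreasing, $1\leq\tau_n\leq4n$, $\tau_{n+m}\leq\tau_n+\tau_m$, and $\tau_n(\X')=\tau_n(\X)$.

On an atom $Q$ of $\mathscr F_{k-1}$, the bilinear form of $\E_kA_k\E_k$ is given by a signed measure $\nu_Q$ on pairs of children of $Q$. Both marginals of $\abs{\nu_Q}$ are at most $\P(\,\cdot\,|Q)$. We call $S$ a \emph{Markov shift} if every $\nu_Q$ is a probability measure, so that both marginals equal $\P(\,\cdot\,|Q)$. In this case
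\begin{equation}\label{eq:markov}
  \pair{Sf}{g}=\sum_{k=1}^n\E\pair{\D_kf(\xi_k)}{\D_kg(\xi_k')},
\end{equation}
where we first draw an atom $Q$ of $\mathscr F_{k-1}$ according to $\P$, and then a pair $(\xi_k,\xi_k')$ of its children according to $\nu_Q$. Put
\begin{equation*}
  M_n:=\sup\big\{\abs{\pair{Sf}{g}}: S\text{ is a Markov shift with $n$ steps},\ \Norm{f}{\infty},\Norm{g}{\infty}\leq1\big\}.
\end{equation*}

\begin{lemma}\label{lem:markov}
We have $M_n\leq\tau_n\lesssim M_n$, with an absolute implied constant.
\end{lemma}

\begin{proof}
The first inequality is clear. For the second, let $\nu$ be the measure that represents $\D_kA_k\D_k$ on $Q$. Its marginals vanish, and those of $\abs{\nu}$ are at most $4\P(\,\cdot\,|Q)$. Thus $\nu^+/2$ and $\nu^-/2$ have the same marginals, and these are at most $\P(\,\cdot\,|Q)$. Adding to both the normalised product of the missing marginals, we see that every shift is twice a difference of two Markov shifts.

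So let $S$ be a Markov shift, and $\Norm{f}{2},\Norm{g}{2}\leq1$ with $f_0=0$ and $g_0=0$. Put $z=(f,g)$, use the maximum norm $\abs{\cdot}$ on $\X\oplus\X'$, and write $z_k^*=\max_{l\leq k}\abs{z_l}$. Davis' decomposition gives $z=z^{\rm g}+z^{\rm b}$, where both martingales start at zero and
\begin{equation*}
  \abs{\D_kz^{\rm g}}\leq8z^*_{k-1},\qquad\BNorm{\sum_k\abs{\D_kz^{\rm b}}}{2}\lesssim\Norm{z_n^*}{2}\lesssim1.
\end{equation*}
By \eqref{eq:markov} and the Cauchy--Schwarz inequality,
\begin{equation*}
  \abs{\pair{Sf}{g}-\pair{Sf^{\rm g}}{g^{\rm g}}}
  \leq16\,\E\sum_kz^*_{k-1}\abs{\D_kz^{\rm b}}+\E\sum_k\abs{\D_kz^{\rm b}}^2\lesssim1.
\end{equation*}
The sequence $w_k:=\max_{l<k}\abs{z^{\rm g}_l}+8z^*_{k-1}$ is predictable and non-decreasing. It dominates $\abs{z^{\rm g}_{k-1}}$ and $\abs{z^{\rm g}_k}$, and $\Norm{w_n}{2}\lesssim1$. For $a\in\Z$, let
\begin{equation*}
  (f^a,g^a):=\sum_k1_{\{2^{a-1}<w_k\leq2^a\}}\D_kz^{\rm g}.
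\end{equation*}
These functions are bounded by $2^{a+1}$, and $\pair{Sf^{\rm g}}{g^{\rm g}}=\sum_a\pair{Sf^a}{g^a}$. Apply the definition of $M_n$ on each atom at which $w_k$ first enters $(2^{a-1},2^a]$. This gives
\begin{equation*}
  \abs{\pair{Sf^a}{g^a}}\leq4^{a+1}M_n\P(w_n>2^{a-1}),
\end{equation*}
and the sum over $a$ is $\lesssim M_n$. Since $M_n\geq1$, the lemma follows.
\end{proof}

By \eqref{eq:markov}, a Markov shift of $f$ is a conditional expectation of a martingale tangent to $(f_k-f_0)$. Martingale transforms are also shifts. Hence $\tau_n$ is bounded exactly in the UMD spaces, by the tangent martingale inequality \cite[Section 4.4]{HNVW}.

\begin{lemma}\label{lem:type}
If $\X$ has martingale type $p$ and martingale cotype $q$, then $\tau_n(\X)\lesssim n^{1/p-1/q}$.
\end{lemma}

\begin{proof}
Using type, H\"older's inequality and cotype, we have
\begin{equation*}
\begin{split}
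  \Norm{Sf}{2}&\lesssim n^{1/p-1/2}\Big(\sum_k\Norm{\D_kA_k\D_kf}{2}^2\Big)^{1/2}
  \lesssim n^{1/p-1/2}\Big(\sum_k\Norm{\D_kf}{2}^2\Big)^{1/2}\\
  &\leq n^{1/p-1/q}\BNorm{\Big(\sum_k\Norm{\D_kf}{\X}^q\Big)^{1/q}}{2}\lesssim n^{1/p-1/q}\Norm{f}{2}.\qedhere
\end{split}
\end{equation*}
\end{proof}

\section{Eliminating the symbol}

Since $\D_kb$ is a martingale difference,
\begin{equation}\label{eq:form}
  \pair{\Pi_bf}{g}=\E\sum_k\D_kb\,\pair{f_{k-1}}{\D_kg}.
\end{equation}
For a fixed filtration, let $\pi$ be the least constant such that, for all $f$, $g$ and $j$,
\begin{equation}\label{eq:pi}
  \E_j\sum_{k>j}\pair{f_{k-1}}{\D_kg}^2\leq\pi^2\Norm{f}{L_\infty(\X)}^2\Norm{g}{L_\infty(\X')}^2.
\end{equation}
It is finite because the filtration has finite length.

\begin{lemma}\label{lem:qv}
For every regular filtration and every $s\in(1,\infty)$,
\begin{equation*}
  \sup_{\Norm{b}{\BMO}\leq1}\Norm{\Pi_b}{L_s(\X)\to L_s(\X)}\asymp\pi,
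\end{equation*}
with constants depending only on $s$ and $\rho$.
\end{lemma}

\begin{proof}
Denote the supremum by $P$. Given $\Norm{f}{\infty},\Norm{g}{\infty}\leq1$ and an atom $Q$ of $\mathscr F_j$, choose the symbol
\begin{equation*}
  b:=1_Q\sum_{k>j}\pair{f_{k-1}}{\D_kg}.
\end{equation*}
Then $\Norm{b}{\BMO}\leq\pi$, and \eqref{eq:form} gives
\begin{equation*}
  \E1_Q\sum_{k>j}\pair{f_{k-1}}{\D_kg}^2=\pair{\Pi_b(1_Qf)}{1_Qg}\leq P\pi\,\P(Q).
\end{equation*}
Thus $\pi^2\leq P\pi$, and so $\pi\leq P$.

Conversely, let $\Norm{b}{\BMO}$, $\Norm{f}{s}$ and $\Norm{g}{s'}$ be at most one. The sequence
\begin{equation*}
  w_k:=\max_{l<k}\big[(\E_l\Norm{f}{\X})^s+(\E_l\Norm{g}{\X'})^{s'}\big]
\end{equation*}
is predictable, and $\E w_n\lesssim1$ by Doob's inequality. Fix $a\in\Z$, and let $Q$ be an atom of $\mathscr F_j$ on which $w_{j+1}$ is the first term of the sequence in $(2^{a-1},2^a]$. On $Q$, the index $t:=\max\{k:w_k\leq2^a\}$ is a stopping time. By regularity, $\Norm{f_t}{\X}\leq\rho2^{a/s}$ and $\Norm{g_t}{\X'}\leq\rho2^{a/s'}$ there. The Cauchy--Schwarz inequality and \eqref{eq:pi}, applied to $1_Qf_t$ and $1_Qg_t$, give
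\begin{equation*}
  \Babs{\E1_Q\sum_{j<k\leq t}\D_kb\,\pair{f_{k-1}}{\D_kg}}\leq\rho^22^a\pi\,\P(Q).
\end{equation*}
For fixed $a$, these atoms are disjoint and contained in $\{w_n>2^{a-1}\}$. Terms with $w_k=0$ vanish. Hence $\abs{\pair{\Pi_bf}{g}}\lesssim\pi\sum_a2^a\P(w_n>2^{a-1})\lesssim\pi$.
\end{proof}

\section{The convex function and its consequences}

Inequality \eqref{eq:U} concerns one direction at a time. The point of the next lemma is that convexity turns it into a bound for the pairing of two \emph{different} directions. This is what will allow us to control shifts.

\begin{lemma}\label{lem:excess}
Let $U$ be as in Theorem \ref{thm:char}\eqref{c:U}, and let $z=(x,y)\in B$. Restrict $U$ to a finite-dimensional subspace that contains $z$, let $\ell$ be a subgradient of the restriction at $z$, and put $e(w):=U(z+w)-U(z)-\ell(w)$. If $w=(u,v)$ and $w'=(u',v')$ lie in this subspace and $z+w,z+w'\in B$, then
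\begin{equation*}
  \pair{x}{v'}^2+\pair{u}{v'}^2\lesssim e(w)+e(w').
\end{equation*}
\end{lemma}

\begin{proof}
The function $e$ is convex and non-negative, and $e(0)=0$. So it is at most $e(w)+e(w')$ on the triangle with vertices $0,w,w'$. Write $A(t,h):=\pair{x+tu+hu'}{v'}$. If $t,h\geq0$ and $t+2h\leq1$, then \eqref{eq:U} at the point $z+tw+hw'$, with the increment $hw'$, gives
\begin{equation*}
  h^2A(t,h)^2\leq\frac{e(tw)+e(tw+2hw')}{2}\leq e(w)+e(w').
\end{equation*}
It remains to note that
\begin{equation*}
  \pair{x}{v'}=2A(0,\tfrac14)-A(0,\tfrac12),\qquad
  \pair{u}{v'}=2A(\tfrac12,\tfrac14)-2A(0,\tfrac14).\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:squares}
Let $U$ be as in Theorem \ref{thm:char}\eqref{c:U}. For any filtration, any Markov shift, and $\Norm{f}{\infty},\Norm{g}{\infty}\leq1$, we have
\begin{equation*}
  \E\sum_k\pair{f_{k-1}}{\D_kg}^2+\sum_k\E\pair{\D_kf(\xi_k)}{\D_kg(\xi_k')}^2\lesssim\sup_B\abs{U}.
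\end{equation*}
\end{proposition}

\begin{proof}
After halving $f$ and $g$, the martingale $z_k=(f_k,g_k)$ takes values in a finite-dimensional section of $B$. On each atom of $\mathscr F_{k-1}$, apply Lemma \ref{lem:excess} with $z=z_{k-1}$, $w=\D_kz(\xi_k)$ and $w'=\D_kz(\xi_k')$. Both increments have the conditional law of $\D_kz$, so the linear terms have mean zero, and
\begin{equation*}
  \E e(w)=\E e(w')=\E U(z_k)-\E U(z_{k-1}).
\end{equation*}
The sum over $k$ telescopes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Assume \eqref{c:P}. For $z\in B$, let $V(z)$ be the supremum of $\E\sum_k\pair{f_{k-1}}{\D_kg}^2$ over all finite dyadic martingales $(f_k,g_k)$ in $B$ that start at $z$. By Lemma \ref{lem:qv}, $V$ is bounded. A martingale that starts at $z=(x,y)$ may first jump to $z\pm w$, where $w=(u,v)$, and then continue in an arbitrary way. Hence
\begin{equation*}
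  V(z)\geq\frac{V(z+w)+V(z-w)}{2}+\pair{x}{v}^2.
\end{equation*}
So $U:=-V$ satisfies \eqref{eq:U}. Being bounded and midpoint convex on an open convex set, it is convex. This proves \eqref{c:U}.

Proposition \ref{prop:squares} shows that \eqref{c:U} implies \eqref{c:qv}. Applying \eqref{c:qv} on each atom bounds the constant $\pi$ in \eqref{eq:pi}, and Lemma \ref{lem:qv} then gives \eqref{c:all}. Finally, \eqref{c:P} is a special case of \eqref{c:all}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{m:nec}]
Proposition \ref{prop:squares}, formula \eqref{eq:markov} and the Cauchy--Schwarz inequality give $M_n\lesssim n^{1/2}$. By Lemma \ref{lem:markov}, $\tau_n\lesssim n^{1/2}$.

Suppose that $\X$ has no equivalent uniformly convex norm. By the theorems of Enflo \cite{Enflo} and James \cite{James}, for every $n$ there are $x_1,\ldots,x_{2^n}$ in the unit ball of $\X$ and $y_1,\ldots,y_{2^n}$ in that of $\X'$ such that $\pair{x_i}{y_j}$ is $\frac12$ for $j\leq i$ and $0$ otherwise. Put $f(i)=x_i$ and $g(i)=y_i$ on $\{1,\ldots,2^n\}$ with its dyadic filtration.

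Let $\bar x$ be the average of $f$ over a dyadic interval $I$. The quantity $\pair{\bar x}{y_j}$ decreases by $\frac14$ when $j$ in the left half of $I$ is increased by $\abs{I}/2$. Hence $\abs{\pair{f_{k-1}}{\D_kg}}=\frac18$ everywhere, for every $k\leq n$. This contradicts Theorem \ref{thm:char}\eqref{c:qv}.
\end{proof}

\section{A decomposition of the paraproduct into shifts}

Together with Lemma \ref{lem:qv}, the following result proves Theorem \ref{thm:main}\eqref{m:suff}. By Lemma \ref{lem:type}, it also proves Theorem \ref{thm:type}\eqref{t:up}.

\begin{proposition}\label{prop:sewing}
For every regular filtration of length $n$, the constant in \eqref{eq:pi} satisfies
\begin{equation*}
  \pi\lesssim\sum_{1\leq4^j\leq n}2^{-j}\tau_{4^j},
\end{equation*}
where the implied constant depends only on $\rho$.
\end{proposition}

By restricting to an atom, it is enough to prove \eqref{eq:pi} for $j=0$ and trivial $\mathscr F_0$. In view of \eqref{eq:form} and duality in the scalar space $L_2$, we need to estimate $\pair{\Pi_bf}{g}$ when
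\begin{equation*}
  \Norm{b}{2}\leq1,\qquad\Norm{f}{\infty}\leq1,\qquad\Norm{g}{\infty}\leq1.
\end{equation*}
We fix such functions. Let $\beta_k$ be the maximum of $\abs{\D_kb}$ over the current atom of $\mathscr F_{k-1}$. This sequence is predictable, and $\sum_k\E\beta_k^2\leq\rho$ by regularity.

\subsection{The partitions}
By a \emph{partition} we mean a random set $\mathscr T\subseteq\{0,\ldots,n\}$ that contains $0$ and $n$, and for which $\{k\in\mathscr T\}\in\mathscr F_k$ for every $k$. Its \emph{blocks} are the intervals $(t,t']$ between consecutive elements.

Let $J\geq0$ be minimal with $4^J\geq n$, and put $\mathscr T_J:=\{0,\ldots,n\}$. We define $\mathscr T_j\subseteq\mathscr T_{j+1}$ for $j=J-1,\ldots,0$ by merging blocks. Start from $0\in\mathscr T_j$. The successor of $t<n$ in $\mathscr T_j$ is the first $t'\in\mathscr T_{j+1}$ after $t$ for which one of the following holds:
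\begin{enumerate}
  \item[(a)] $t'=n$;
  \item[(b)] $\abs{b_{t'}-b_t}>2^{-j}$;
  \item[(c)] $t'<n$ and $\beta_{t'+1}>2^{-j}$;
  \item[(d)] $t'$ is the eighth element of $\mathscr T_{j+1}$ after $t$.
\end{enumerate}
Each condition can be decided at time $t'$, so $\mathscr T_j$ is a partition. Let $N_j$ be the number of its blocks. The role of (b) and (c) is to keep the increments of $b$ small, while (d) bounds the number of shifts that we will need at each level.

\begin{lemma}\label{lem:blocks}
We have $\E N_j\leq2(2+\rho)4^j$. Moreover, if $j<J$ and $(t,t']$ is a block of $\mathscr T_{j+1}$ with $t\notin\mathscr T_j$, then $\abs{b_{t'}-b_t}\leq2^{1-j}$.
\end{lemma}

\begin{proof}
By orthogonality, the squares of the increments of $b$ over the blocks of $\mathscr T_j$ have a sum of expectation at most one. So the expected number of blocks that end by (b) is at most $4^j$. For (c), it is at most $\rho4^j$. Therefore
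\begin{equation*}
  \E N_j\leq(2+\rho)4^j+\tfrac18\E N_{j+1}.
\end{equation*}
Since $N_J=n\leq4^J$, the first claim follows by downward induction.

For the second claim, we check two further facts by downward induction:
\begin{align}
  &k\in\mathscr T_j\quad\text{whenever }\beta_{k+1}>2^{-j},\label{eq:cut}\\
  &\abs{b_{t'}-b_t}\leq2^{1-j}+\beta_{t'}\quad\text{for every block $(t,t']$ of $\mathscr T_j$}.\label{eq:incr}
\end{align}
Both are clear for $j=J$. If $\beta_{k+1}>2^{-j}$, then $k\in\mathscr T_{j+1}$ by induction, and so $k\in\mathscr T_j$ by (c). For \eqref{eq:incr}, let $t''$ be the predecessor of $t'$ in $\mathscr T_{j+1}$. Then $\abs{b_{t''}-b_t}\leq2^{-j}$, because either $t''=t$ or (b) failed at $t''$. Also $\abs{b_{t'}-b_{t''}}\leq2^{-j}+\beta_{t'}$ by induction.

Now let $(t,t']$ be a block of $\mathscr T_{j+1}$ with $t\notin\mathscr T_j$. Then $t'-1\notin\mathscr T_j$, so $\beta_{t'}\leq2^{-j}$ by \eqref{eq:cut}. It remains to apply \eqref{eq:incr} at level $j+1$.
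\end{proof}

\subsection{The telescoping sum}
Define
\begin{equation*}
  \Lambda_j:=\E\sum_{(t,t']\text{ block of }\mathscr T_j}(b_{t'}-b_t)\pair{f_t}{g}.
\end{equation*}
Then $\Lambda_J=\pair{\Pi_bf}{g}$. By the Cauchy--Schwarz inequality, $\abs{\Lambda_0}\leq(\E N_0)^{1/2}\lesssim1$. Thus Proposition \ref{prop:sewing} follows from the next estimate.

\begin{lemma}
For $0\leq j<J$, we have $\abs{\Lambda_{j+1}-\Lambda_j}\lesssim2^{-j}\tau_{4^j}$.
\end{lemma}

\begin{proof}
Let $0=t_0<t_1<\cdots$ enumerate $\mathscr T_j$, with $t_i:=n$ for $i\geq N_j$. For $1\leq r\leq8$, let $t_{i,r}$ be the $r$-th element of $\mathscr T_{j+1}$ in $(t_{i-1},t_i]$, or $t_i$ if there are fewer than $r$ such elements. These are stopping times, and $t_{i,8}=t_i$ by (d). The first sub-block of each block contributes equally to $\Lambda_j$ and $\Lambda_{j+1}$, so
\begin{equation}\label{eq:diff}
  \Lambda_{j+1}-\Lambda_j=\sum_{r=1}^7\E\sum_{i\geq1}\eta_{i,r}\pair{f_{t_{i,r}}-f_{t_{i-1}}}{g},\qquad
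  \eta_{i,r}:=b_{t_{i,r+1}}-b_{t_{i,r}}.
\end{equation}
If $\eta_{i,r}\neq0$, then $t_{i-1}<t_{i,r}<t_i$. Hence $\abs{\eta_{i,r}}\leq2^{1-j}$ by Lemma \ref{lem:blocks}.

Fix $r$. Consider the filtration $\mathscr G_i:=\mathscr F_{t_i}$, with difference operators $\Delta_i$, and the operators
\begin{equation*}
  A_i\phi:=2^{j-1}\eta_{i,r}\,\E(\phi|\mathscr F_{t_{i,r}}).
\end{equation*}
They are contractive on $L_1$ and $L_\infty$, and they commute with $\mathscr G_{i-1}$-measurable multipliers. Moreover, $\eta_{i,r}$ is $\mathscr G_i$-measurable and has mean zero given $\mathscr F_{t_{i,r}}$. Consequently,
\begin{equation*}
  \eta_{i,r}(f_{t_{i,r}}-f_{t_{i-1}})=2^{1-j}\Delta_iA_i\Delta_if.
\end{equation*}

Split the sum over $i$ into the runs $l4^j<i\leq(l+1)4^j$, where $l\geq0$. The $l$-th run is $2^{1-j}$ times a shift with $4^j$ steps. It vanishes outside the event $\{N_j>l4^j\}$, which belongs to $\mathscr G_{l4^j}$. Restricting $f$ and $g$ to this event, we bound the $r$-th term of \eqref{eq:diff} by
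\begin{equation*}
  2^{1-j}\tau_{4^j}\sum_{l\geq0}\P(N_j>l4^j)\leq2^{1-j}\tau_{4^j}(1+4^{-j}\E N_j)\lesssim2^{-j}\tau_{4^j}.\qedhere
\end{equation*}
\end{proof}

\section{Finite singular integrals}

We now prove Theorem \ref{thm:main}\eqref{m:cz}. A \emph{singular integral with $n$ scales} is an integral operator $T$ on a doubling metric measure space $(E,d,\mu)$ with the following properties, as in \cite{H}:
\begin{itemize}
  \item its kernel is an $\omega$-standard kernel, where $\int_0^1\omega(t)(1+\log\frac1t)\frac{dt}{t}<\infty$;
  \item the kernel vanishes unless $r\leq d(u,v)<2^nr$, for some $r>0$;
  \item $T$ is bounded on the scalar space $L_2(\mu)$.
\end{itemize}
Estimates for such operators may depend on the doubling constant, the kernel constants and the scalar norm, but not otherwise on $E$ or $T$.

\subsection{The upper bound}
We quote the decomposition proved in \cite[Sections 4--7]{H}. For boundedly supported $f$ and $g$, the pairing $\pair{Tf}{g}$ is an average, over random dyadic systems with scale ratio $\delta$, of a sum of the following terms. The generation $i$ runs through $O(n)$ consecutive integers.
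\begin{enumerate}
  \item[(i)] An error of size $O(\Norm{f}{2}\Norm{g}{2})$, in any Banach space.
  \item[(ii)] The terms $\pair{\Pi_{T1}f}{g}$ and $\pair{f}{\Pi_{T^*1}g}$, restricted to these generations. Both symbols have BMO norm $O(1)$.
  \item[(iii)] A sum $\sum_{m\geq1}\omega(\delta^m)\sum_i\pair{A_{m,i}f}{g}$. Here $A_{m,i}$ acts separately in each cube of generation $i-m$, is bounded on $L_1$ and $L_\infty$ uniformly in $m$ and $i$, and is unchanged by composition with $\E_{i+1}-\E_{i-m}$ on either side.
\end{enumerate}
By Lemma \ref{lem:qv} and Proposition \ref{prop:sewing}, applied to $\X$ and $\X'$, the paraproducts in (ii) have norm $\lesssim\tau_n$. In (iii), fix $m$ and let $i$ run through a residue class modulo $m+1$. The resulting sum is a bounded multiple of a shift with $O(n)$ steps. So the total norm in (iii) is $\lesssim\tau_n\sum_m(m+1)\omega(\delta^m)\lesssim\tau_n$, as required.

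\subsection{Test operators}
The converse needs only one family of operators. Give $\Z_4^N$ the uniform probability measure and the filtration of its coordinates. Let $R_k\phi(a):=\phi(a-e_k)$, where $e_k$ is the $k$-th coordinate vector. For $\mathscr K\subseteq\{1,\ldots,N\}$, put
\begin{equation*}
  T_{\mathscr K}:=\sum_{k\in\mathscr K}(R_k-I)\E_k=\sum_{k\in\mathscr K}\D_k(R_k-I)\D_k,\qquad
  \kappa_N:=\max_{\mathscr K}\Norm{T_{\mathscr K}}{L_2(\X)\to L_2(\X)}.
\end{equation*}
The scalar norm of $T_{\mathscr K}$ is at most $2$. Let $d(a,a'):=4^{-l}$, where $l$ is the first index with $a_l\neq a_l'$. Off the diagonal, the kernel of $T_{\mathscr K}$ is $O(4^l)$ and depends only on $l$, $a_l$ and $a_l'$. The diagonal contributes a bounded multiple of the identity. Apart from this multiple, $T_{\mathscr K}$ is therefore a singular integral with $O(N)$ scales and absolute constants.

Under the hypothesis of the converse, we thus have $\kappa_N\lesssim N^\theta$ with $\theta<1$. This forces $\X$ to have nontrivial Rademacher type. Indeed, let $f(a)\in\ell_1(\Z_4^N)$ be the point mass at $a$, and let $\mathscr K=\{1,\ldots,N\}$. The atoms of $\mathscr F_k$ containing $a-e_k$ are pairwise disjoint for $k=1,\ldots,N$, and the measure $T_{\mathscr K}f(a)$ gives the $k$-th of them mass $1-\sum_{l<k}4^{l-k}\geq\frac23$. So $\X$ cannot contain the finite-dimensional $\ell_1$ spaces uniformly. It follows that both $\X$ and $\X'$ have nontrivial type; see \cite{Pisier16}.

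The next lemma now completes the proof of Theorem \ref{thm:main}.

\begin{lemma}
If $\X$ and $\X'$ have nontrivial type, then $\tau_n\lesssim1+\kappa_{nm}$ for some integer $m\lesssim\log2n$.
\end{lemma}

\begin{proof}
Choose a Markov shift $S$, on a filtration with trivial $\mathscr F_0$, and $\mathscr F_n$-measurable functions with $\Norm{f}{\infty},\Norm{g}{\infty}\leq1$ and $\pair{Sf}{g}\geq\frac9{10}M_n$. We imitate them on $\Z_4^{nm}$ by random sampling.

To each word $a$ of length $km$, where $0\leq k\leq n$, we assign a random atom $Q(a)$ of $\mathscr F_k$. The empty word gets the whole space. Suppose that $Q(a)=Q$ has been assigned. Independently for each $a'\in\Z_4^{m-1}$, run a stationary Markov chain $\xi^0,\ldots,\xi^3$ on the children of $Q$ whose consecutive pairs have law $\nu_Q$. Put $Q(a,a',r):=\xi^r$.

For $a\in\Z_4^{nm}$, let $Q_k(a)$ be the atom assigned to the first $km$ letters of $a$. For fixed $a$, these atoms form a random branch of the original filtration, with law $\P$. Define
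\begin{equation*}
  F(a):=\sum_{k=1}^n\big[\D_kf(Q_k(a))-\mu_k(a)\big],
\end{equation*}
where $\mu_k$ is the average of $\D_kf(Q_k(\cdot))$ over the $k$-th group of $m$ letters. The $k$-th bracket is then $(\E_{km}-\E_{(k-1)m})F$. Define $G$ and $\mu_k'$ from $g$ in the same way.

Given $Q_{k-1}(a)$, the vector $\mu_k(a)$ is the mean of $4^{m-1}$ independent centred vectors of norm at most $2$. By nontrivial type, we can choose $m\lesssim\log2n$ so that all $\mu_k(a)$ and $\mu_k'(a)$ have norm at most $1/n$ in mean square. Then $\E\Norm{F}{2}^2\leq9$ and $\E\Norm{G}{2}^2\leq9$.

Take $\mathscr K=\{m,2m,\ldots,nm\}$. We have
\begin{equation*}
  (T_{\mathscr K}+I)F=\sum_{k=1}^nR_{km}(\E_{km}-\E_{(k-1)m})F.
\end{equation*}
Pairing this with $G$ evaluates $\D_kf$ at $\xi^{r-1}$ and $\D_kg$ at $\xi^r$, with $r\in\Z_4$. Three of these four pairs have law $\nu_Q$. The remaining pair $(\xi^3,\xi^0)$ defines another Markov shift $S'$. Hence
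\begin{equation*}
\begin{split}
  9(\kappa_{nm}+1)\geq\E\pair{(T_{\mathscr K}+I)F}{G}
  &=\tfrac34\pair{Sf}{g}+\tfrac14\pair{S'f}{g}-\sum_{k=1}^n\E\pair{\mu_k}{\mu_k'}\\
  &\geq\big(\tfrac{27}{40}-\tfrac14\big)M_n-1.
\end{split}
\end{equation*}
We conclude by Lemma \ref{lem:markov}.
\end{proof}

\section{Examples at and beyond the threshold}

It remains to prove Theorem \ref{thm:type}\eqref{t:low}. Since $\theta\geq\frac12$, we have $1<p<2<q<\infty$. Choose $\eta\in(0,1)$ so small that the equations
\begin{equation*}
  \frac1p=\frac{1-\eta}{p_0}+\frac\eta2,\qquad\frac1q=\frac{1-\eta}{q_0}+\frac\eta2
\end{equation*}
define exponents $1<p_0<2<q_0<\infty$. Then $\theta_0:=1/p_0-1/q_0$ satisfies $(1-\eta)\theta_0=\theta$.

We will interpolate between a Hilbert space and a space built from iterated $\ell_{p_0}(\ell_{q_0})$ lattices, of the kind used in \cite{Bourgain,Qiu}. The lattices produce the power of $n$. Orthogonality in the Hilbert space produces the additional logarithm that is needed at the endpoint.

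\subsection{The space}
Let $n=2^J$, and let $W$ be the complex vector space with basis $e_a$, $a\in\{-1,1\}^n$. Write $a|k$ for the first $k$ letters of $a$. Define functionals on $W$ by $\lambda_k^a(e_{a'}):=1$ if $a|k=a'|k$, and $0$ otherwise.

For $0\leq j<J$, put $K=2^j$ and $m=n/(2K)$; the dependence of $K$ and $m$ on $j$ will be implicit. Given signs $\sigma_{j,i}$, let
\begin{equation*}
  h^a_{j,i}:=\frac1m\sum_{t=1}^m\big(\lambda^a_{2mi+t}-\lambda^a_{2mi+t+m}\big),\qquad
  g_j:=\sum_{i=0}^{K-1}\sigma_{j,i}h^a_{j,i}.
\end{equation*}

\begin{lemma}\label{lem:space}
Let $\mathscr J\subseteq\{0,\ldots,J-1\}$ be non-empty. There is a space $\X=(W,\Norm{\cdot}{\X})$ of martingale type $p$ and martingale cotype $q$, with constants depending only on $p$ and $q$, such that for all $a$ and all choices of signs,
\begin{equation*}
  \Norm{e_a}{\X}\leq\sqrt2,\qquad\BNorm{\sum_{j\in\mathscr J}2^{-j(1-\theta)}g_j}{\X'}\leq2\abs{\mathscr J}^{1-\eta/2}.
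\end{equation*}
\end{lemma}

\begin{proof}
\emph{The Hilbert norm.} For $x=\sum_ax_ae_a$, put
\begin{equation*}
  \Norm{x}{\X_1}^2:=\frac1n\sum_{k=1}^n\sum_{c\in\{-1,1\}^k}\Babs{\sum_{a:\,a|k=c}x_a}^2.
\end{equation*}
Then $\Norm{e_a}{\X_1}=1$ and $\Norm{\sum_k\alpha_k\lambda_k^a}{\X_1'}\leq n^{1/2}\Norm{\alpha}{\ell_2}$. The coefficient sequence of $g_j$ is a signed sum of the Haar functions of level $j$, with values $\pm1/m$. These sequences are orthogonal for different $j$, so
\begin{equation}\label{eq:X1}
  \BNorm{\sum_{j\in\mathscr J}c_j2^{-j}g_j}{\X_1'}\leq2\abs{\mathscr J}^{1/2}\qquad\text{if }\abs{c_j}=1.
\end{equation}

\emph{The lattice norm.} For a function $x$ on a finite rooted forest, define recursively
\begin{equation*}
  N(v):=\Big(\abs{x(v)}^{q_0}+\Big(\sum_{c\text{ child of }v}N(c)^{p_0}\Big)^{q_0/p_0}\Big)^{1/q_0},\qquad
  \|x\|:=\Big(\sum_{v\text{ root}}N(v)^{p_0}\Big)^{1/p_0}.
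\end{equation*}
This lattice is $p_0$-convex and $q_0$-concave with constants one. The indicator of a branch with $K$ nodes has norm $K^{1/q_0}$. If no node in a set $A$ is an ancestor of another, then $(\sum_{v\in A}\abs{x(v)}^{p_0})^{1/p_0}\leq\|x\|$, by induction on the height.

Fix $j$, an integer $1\leq t\leq m$, and a map $\chi:\{-1,1\}^m\to\{-1,1\}$. We use the forest whose nodes at height $i$, for $0\leq i<K$, are the pairs in $\{-1,1\}^{2mi+t}\times\{-1,1\}$. Put
\begin{equation*}
  v_i(a):=\big(a|(2mi+t),\ \chi(a_{2mi+t+1},\ldots,a_{2mi+t+m})\big).
\end{equation*}
For $i\geq1$, the parent of a node $(c,\pm1)$ at height $i$ is $v_{i-1}(a)$, where $a$ is any extension of $c$. The nodes $v_i(a)$ then form a branch. Define a linear map $L=L_{j,t,\chi}$ from $W$ into the lattice by
\begin{equation*}
  Le_a:=K^{-1/q_0}\sum_{i=0}^{K-1}1_{\{v_i(a)\}},
\end{equation*}
so that $\|Le_a\|=1$.

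Let $\bar v_i(a)$ be $v_i(a)$ with its second component reversed. None of the nodes $\bar v_i(a)$ is an ancestor of another. A uniformly random $\chi$ separates two distinct words with probability $\frac12$. Checking on the basis vectors, we therefore find that
\begin{equation*}
  \operatorname*{ave}_\chi\,(Lx)(\bar v_i(a))=\tfrac12K^{-1/q_0}\big(\lambda^a_{2mi+t}-\lambda^a_{2mi+t+m}\big)(x).
\end{equation*}
Averaging over $t$, summing over $i$ and using H\"older's inequality, we obtain
\begin{equation*}
  \abs{g_j(x)}\leq2K^{1/q_0+1/p_0'}\operatorname*{ave}_{t,\chi}\|L_{j,t,\chi}x\|
  =2K^{1-\theta_0}\operatorname*{ave}_{t,\chi}\|L_{j,t,\chi}x\|.
\end{equation*}
Now put
\begin{equation*}
  \Norm{x}{\X_0}^2:=\Norm{x}{\X_1}^2+\operatorname*{ave}_{j\in\mathscr J}\operatorname*{ave}_{t,\chi}\|L_{j,t,\chi}x\|^2.
\end{equation*}
Then $\Norm{e_a}{\X_0}=\sqrt2$ and
\begin{equation}\label{eq:X0}
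  \BNorm{\sum_{j\in\mathscr J}c_j2^{-j(1-\theta_0)}g_j}{\X_0'}\leq2\abs{\mathscr J}\qquad\text{if }\abs{c_j}=1.
\end{equation}
The space $\X_0$ is a subspace of a lattice that is $p_0$-convex and $q_0$-concave with constants one. By \cite[Theorem 1.f.1]{LT} and \cite{Pisier75}, it has martingale type $p_0$ and martingale cotype $q_0$, with constants depending only on these exponents.

\emph{Interpolation.} Let $\X:=[\X_0,\X_1]_\eta$. Martingale type $p$ and martingale cotype $q$ amount to the boundedness of the maps $(\phi_k)\mapsto\sum_k\D_k\phi_k$ from $\ell_p(L_p(\X))$ to $L_p(\X)$, and $\phi\mapsto(\D_k\phi)$ from $L_q(\X)$ to $\ell_q(L_q(\X))$. Both bounds follow by interpolation, as does $\Norm{e_a}{\X}\leq\sqrt2$. Finally, apply the three lines lemma to
\begin{equation*}
  \zeta\mapsto\sum_{j\in\mathscr J}2^{-j[(1-\zeta)(1-\theta_0)+\zeta]}g_j,
\end{equation*}
using \eqref{eq:X0} for $\operatorname{Re}\zeta=0$ and \eqref{eq:X1} for $\operatorname{Re}\zeta=1$. At $\zeta=\eta$, the expression in square brackets is $1-\theta$.
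\end{proof}

\subsection{The paraproduct}
Consider the dyadic filtration of length $2n$ generated by independent random signs in the order $a_1,\eps_1,\ldots,a_n,\eps_n$. Let
\begin{equation*}
  f:=e_a,\qquad b:=n^{-1/2}\sum_{l=1}^n\eps_l,\qquad f^{(l)}:=\E(f|a_1,\ldots,a_l).
\end{equation*}
Then $\Norm{b}{\BMO}\leq1$, $\Norm{f}{\infty}\leq\sqrt2$, and $\Pi_bf=n^{-1/2}\sum_l\eps_lf^{(l)}$.

We have $\lambda_k^a(f^{(l)})=\min(1,2^{l-k})$. Thus $(\lambda_k^a-\lambda^a_{k+m})(f^{(l)})$ is non-negative and non-random, and it is at least $\frac12$ for $k\leq l<k+m$. It follows that the numbers $\varphi_{j,i}(l):=h^a_{j,i}(f^{(l)})$ are non-random, and their sum over $2mi<l\leq2m(i+1)$ is at least $m/2$. By the inequalities of Khintchine and Cauchy--Schwarz,
\begin{equation*}
  \E\abs{h^a_{j,i}(\Pi_bf)}\gtrsim n^{-1/2}\Norm{\varphi_{j,i}}{\ell_2}\gtrsim(m/n)^{1/2}\asymp2^{-j/2}.
\end{equation*}
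At each point of the probability space, choose $\sigma_{j,i}$ to be the sign of $h^a_{j,i}(\Pi_bf)$. There are $2^j$ values of $i$ for each $j$, so Lemma \ref{lem:space} gives
\begin{equation*}
  P_{2n}(\X)\gtrsim\E\Norm{\Pi_bf}{\X}\gtrsim\abs{\mathscr J}^{\eta/2-1}\sum_{j\in\mathscr J}2^{j(\theta-1/2)}.
\end{equation*}

If $\theta>\frac12$, take $\mathscr J=\{J-1\}$ to get $P_{2n}(\X)\gtrsim n^{\theta-1/2}$. If $\theta=\frac12$, take $\mathscr J=\{0,\ldots,J-1\}$ to get $P_{2n}(\X)\gtrsim(\log n)^{\eta/2}$. The $\ell_2$-sum of these spaces over $J\geq1$ still has martingale type $p$ and martingale cotype $q$, by Minkowski's inequality applied to their $L_2$ formulations. Since $P_n$ is non-decreasing in $n$, this completes the proof of Theorem \ref{thm:type}.

\section{Concluding remarks}

The paraproduct property is strictly stronger than the existence of an equivalent uniformly convex norm, and strictly weaker than UMD. Even the boundedness of both $\Pi_b$ and $\Pi_b^*$ does not imply UMD, because the condition $1/p-1/q<1/2$ is preserved by duality.

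Theorem \ref{thm:char} is an exact characterisation. The growth criterion of Theorem \ref{thm:main} identifies the critical exponent, but it does not decide the case in which $\tau_n=O(n^{1/2})$ while $\sum_j2^{-j}\tau_{4^j}$ diverges. The endpoint example, together with Lemma \ref{lem:type}, shows that the bound $\tau_n=O(n^{1/2})$ alone is not sufficient. We do not know whether the paraproduct property forces $\tau_n=o(n^{1/2})$. Nor do we know whether it passes to the dual space, although Theorem \ref{thm:main} shows that it implies $P_n(\X')\lesssim\log2n$.

We have measured growth by all shifts at once, rather than by martingale transforms or by the Hilbert transform alone. Some such choice is needed for quantitative purposes, since Lorist and van Neerven \cite{LvN} have shown that either of the latter two constants can be as large as the square of the other. Finally, we have made no attempt to weaken the kernel regularity in Theorem \ref{thm:main}\eqref{m:cz}. In the scalar case, the question on this point raised in \cite{H} has recently been settled by Li \cite{Li}.

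\end{document}
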